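\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\llb}{\langle\!\langle}
\newcommand{\rrb}{\rangle\!\rangle}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Remodeling in odd dimension]{Shift operators, reflection groups and remodeling for Calabi--Yau orbifolds of odd dimension}
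\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a remodeling theorem for every semi-projective Calabi--Yau orbifold of odd dimension that has a volume-preserving circle action with isolated fixed points. No mirror is assumed. We show that the Seidel shift operator of such a target is a rational matrix function, and we write it as a compressed resolvent. This produces an orthogonal Fuchsian system on $\bP^1$ with reflection monodromy, together with an explicit rational bidifferential. The topological recursion for these data computes the equivariant descendant Gromov--Witten invariants in the stable range and the free energies of genus $g\geq2$. Over $\bC$ it is an equivariant recursion on the monodromy cover of the system, whose Galois group may be infinite. The targets include non-abelian quotients, toric Calabi--Yau orbifolds, canonical bundles of Grassmannians, and quiver varieties times a line. The parity and Calabi--Yau conditions are both necessary, already for affine space.
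\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{Remodeling and its mirror curves}

Bouchard--Klemm--Mari\~no--Pasquetti \cite{BKMP} predicted that the topological recursion \cite{EO07} on the mirror curve of a toric Calabi--Yau threefold computes its Gromov--Witten invariants in every genus. This was proved by Eynard--Orantin \cite{EO15} and, for orbifolds, by Fang--Liu--Zong \cite{FLZ}. Descendants were added in \cite{FLYZ}.

Fang--Lan--Ma \cite{FLM} have treated the non-toric target $[\bC^2/\Gamma]\times\bC$ with $\Gamma$ binary dihedral. Their curve is a relativistic Toda curve with an involution, and their recursion is the equivariant one of Giacchetto--Kramer--Lewa\'nski \cite{GKL}, with coefficients in the sign character.

\subsubsection{The problem of finding the curve}

In these theorems the curve is known in advance from a genus-zero mirror theorem. This leaves open which other targets have a spectral curve, and how to find it.

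Locally there is nothing to find. By Dunin-Barkowski--Orantin--Shadrin--Spitz (DOSS) \cite{DOSS}, every semisimple cohomological field theory (CohFT) is computed by a recursion on formal disks, whose input consists of infinitely many Taylor coefficients. Remodeling asserts that these germs belong to one global object with finitely many parameters. We construct such an object directly from the target. To do so we allow the involution and its sign character to be replaced by a monodromy group and an orthogonal representation.

\subsection{The targets}

We call $\cX$ \emph{admissible} if it is a semi-projective Calabi--Yau orbifold of odd dimension with a volume-preserving action of $\bT=\bC^\times$ with isolated fixed points; see Definition~\ref{def:target}. The following are examples.
\begin{enumerate}
\item $[V/G]$, where $\dim V$ is odd, $G\subset SL(V)$ is finite, and $\bT$ commutes with $G$ and has nonzero weights of sum zero. This includes $[\bC^2/\Gamma]\times\bC$ for every finite $\Gamma\subset SU(2)$.
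\item Semi-projective toric Calabi--Yau orbifolds of odd dimension, with a generic volume-preserving circle.
\item The canonical bundle of a flag variety $G/P$ of even dimension.
\item $Y\times\bC$, where $Y$ is a conical symplectic resolution with a Hamiltonian torus action having finitely many fixed points. For instance, $Y$ may be $T^*(G/P)$, $\mathrm{Hilb}^m(\bC^2)$, or a quiver variety of finite or affine type $A$.
\end{enumerate}

\subsection{The B-model}

Let $H$ be the state space of $\cX$, with normalized idempotents $e_1,\dots,e_N$ and unit $\one=\sum v_je_j$. From genus-zero invariants we construct a finite-dimensional quadratic space $\hH\supset H$ and two operators on it. The operator $\theta$ is skew. The operator $U$ satisfies $Ue_j=\Lambda_je_j$ with $\Lambda_j\neq0$ and vanishes on $H^\perp$. The spectral curve is the monodromy cover of the Fuchsian system
\begin{equation}\label{eq:system}
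(\lambda-U)\,\frac{dI}{d\lambda}=\Big(\theta-\frac12\Big)I .
\end{equation}
The inputs of the recursion are linear in each solution of \eqref{eq:system} on which they are evaluated:
\begin{gather}
x=\log\lambda,\qquad \xi_j(I)=\sqrt{\Lambda_j}\,(e_j,I),\qquad dy=\sum_jv_j\xi_j\,dx,\label{eq:xy}\\
B(I,J)=\bigg(I(\lambda_1),\Big[\frac{\theta}{\lambda_1-\lambda_2}+\frac{\frac12(\lambda_1+\lambda_2)-U}{(\lambda_1-\lambda_2)^2}\Big]J(\lambda_2)\bigg)\,d\lambda_1d\lambda_2.\label{eq:B}
\end{gather}

\subsection{Statement of the main results and outline of the proof}

\subsubsection{Rationality of the shift operator}

Let $R(z)$ be the Givental--Teleman $R$-matrix of $\cX$. Theorem~\ref{thm:rational} says that, for an explicit matrix $\Lambda=\operatorname{diag}(\Lambda_j)$, the formal series
\begin{equation}\label{eq:A}
A(s)=\Big(1+\frac1s\Big)^{-1/2}R\Big(\frac1{s+1}\Big)\,\Lambda\,R\Big(\frac1s\Big)^{-1}
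\end{equation}
is a rational function of $s$, determined by genus-zero invariants. Proposition~\ref{prop:dilation} turns $A$ into the triple $(\hH,\theta,U)$.

\subsubsection{Descendant remodeling and free energies}

Let $\omega_{g,n}$ be the output of the recursion for \eqref{eq:system}--\eqref{eq:B}. The main result is Theorem~\ref{thm:main}. For every admissible $\cX$, $n>0$ and $2g-2+n>0$, it gives
\begin{equation}\label{eq:main}
\omega_{g,n}=\sum_{j_1,\dots,j_n}\sum_{k_1,\dots,k_n}
\bigg(\int_{\Mbar_{g,n}}\Omega_{g,n}(e_{j_1},\dots,e_{j_n})\prod_{m=1}^n\psi_m^{k_m}\bigg)
\bigotimes_{m=1}^n d\big((-\partial_x)^{k_m}\xi_{j_m}\big),
\end{equation}
where $\Omega$ is the equivariant Gromov--Witten CohFT of $\cX$. The Laplace transforms of $\omega_{g,n}$ are the descendant generating series, and the free energies agree for $g\geq2$.

Corollary~\ref{cor:stabilize} recovers, as limits, the invariants of targets of even dimension and of targets whose volume form is not invariant. It applies to $[V/G]$ for every finite $G\subset SL(V)$, including the irreducible subgroups of $SL_3(\bC)$.

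\subsubsection{The complex curve and the scope of the theorem}

Section~\ref{sec:complex} shows that the local monodromies at the points $\Lambda_j$ are products of reflections, and that the monodromy is constant along the Frobenius manifold. It also shows that for $\bC^d$ no differential equation of this kind exists unless $d$ is odd and the weights sum to zero.

The theorem has three limitations. First, the curve need not be compact, and we exhibit an infinite monodromy group for $\bC^5$. Second, we do not prove convergence in the quantum parameters. The theorem is an identity over a field of formal series, and it concerns Riemann surfaces at those points where the series converge. Third, we compare our curve with previously known mirror curves only in the examples of Appendix~\ref{app}.

\subsubsection{Proof strategy}

Equation~\eqref{eq:A} is a difference equation for $R$. Counting sections of an $\cX$-bundle over $\bP^1$ shows that its coefficients have a denominator independent of the curve class. The symplectic condition on $R$ then makes $A$ the compression of the resolvent of a skew operator. The Mellin transform converts the difference equation into \eqref{eq:system}. Since the local solutions of \eqref{eq:system} are unique, the A-model and B-model $R$-matrices agree, with no diagonal ambiguity left to fix. A single identity for $B$ then matches the edges and leaves of the two graph sums.

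\subsection{Relation to previous work}

The closest earlier result is \cite{FLM}, and the final comparison of graph sums follows the method used there and in \cite{FLZ}. The Laplace form of the descendant theorem is modeled on \cite{FLYZ}. For the local correspondence between CohFTs and recursions, see \cite{Eyn,DOSS} and also \cite{XZ}.

For a homogeneous Frobenius manifold, \eqref{eq:system} is Dubrovin's second structure connection. In that setting Milanov \cite{Mil14} formulated the recursion in terms of its solutions, with $x=\lambda$, and the expression \eqref{eq:B} comes from his calculus of phase factors \cite{Mil15}. Global curves for homogeneous theories are studied in \cite{DNOPS}. Replacing $\lambda$ by $\log\lambda$ is the idea of Dubrovin's almost duality \cite{Dub}, which underlies the Toda mirrors of \cite{BMS}. Equivariant theories are not homogeneous in this sense. What is new here is that such a system nevertheless exists for every admissible target, on a space larger than the state space.

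Shift operators go back to Seidel \cite{Sei}. We adapt the localization calculation of \cite{BMO,Iri}, and add a bound on denominators for actions that are not contracting. The passage between difference and differential equations is classical \cite{LS}, and Proposition~\ref{prop:dilation} is a self-dual form of Kalman's minimal realization \cite{Kal}.

\subsection{Overview of the paper}

Section~\ref{sec:A} fixes the A-model conventions, and Section~\ref{sec:shift} proves rationality of the shift operator. Section~\ref{sec:B} constructs the B-model. Section~\ref{sec:R} compares the $R$-matrices, and Section~\ref{sec:main} proves the remodeling theorem. Section~\ref{sec:complex} describes the curve over $\bC$. Appendix~\ref{app} contains explicit equations for linear quotients.

\section{Equivariant orbifold Gromov--Witten theory}\label{sec:A}

In this section we define the targets and recall the standard description of their Gromov--Witten theory by an $R$-matrix.

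\subsection{Admissible targets}

\begin{definition}[Admissible target]\label{def:target}
An \emph{admissible target} is a smooth Deligne--Mumford stack $\cX$ over $\bC$ of odd dimension $d$, with an action of $\bT=\bC^\times$, such that:
\begin{enumerate}
\item the coarse space $X$ is projective over its affinization $X_{\rm aff}$, which is of finite type;
\item the canonical bundle is equivariantly trivial;
\item $X$ has a finite nonempty set of fixed points $p$, and $\bT$ acts trivially on their residual gerbes $BG_p$.
\end{enumerate}
\end{definition}

The condition on the gerbes can be arranged by passing to a finite cover of $\bT$. The tangent space $V_p$ is a representation of $G_p\times\bT$. For $h\in G_p$, diagonalize $h$ and $\bT$ simultaneously, with weights $w_j$ and eigenvalues $e^{2\pi\sqrt{-1}a_j}$, where $0\leq a_j<1$. Then
\[
w_j\neq0,\qquad \sum_jw_j=0,\qquad \age(h)=\sum_ja_j\in\bZ .
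\]

The map $X\to X_{\rm aff}$ is proper and surjective, so its fiber over a fixed point contains a fixed point. Hence $X_{\rm aff}^\bT$ is finite. A $\bT$-fixed stable map lands in one of these fibers. The fixed loci of the moduli spaces of twisted stable maps \cite{AGV} are therefore proper, and virtual localization \cite{GP} defines the equivariant invariants.

Let $\nu$ be the equivariant parameter and $\eta_\nu$ the pairing. The localized Chen--Ruan cohomology $H$ has a basis $\one_h$, indexed by the conjugacy classes of the groups $G_p$. The class $\one_h$ has degree $\age(h)$, and inserting it prescribes the ages $a_j$ at the marking. We set $\nu=1$ unless $\nu$ appears as a subscript.

The Novikov ring consists of series $\sum c_\beta q^\beta$, with $\beta\in H_2(X,\bZ)/\text{torsion}$, that have finitely many terms below each bound on an ample degree. It is a domain. Adjoin formal coordinates $t$ on $H$, and let $K$ be an algebraic closure of the fraction field. Let $\Omega_{g,n}$ be the Gromov--Witten CohFT shifted by $t$, and let $\llb\cdots\rrb_{g,n}$ denote descendant correlators with any number of extra insertions of $t$. We write $\psi$ for ancestor classes and $\bar\psi$ for descendant classes, both on coarse curves. The \emph{origin} is the point $q=t=0$.

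Define $S(z)$ by
\[
\eta(\gamma,S(z)\gamma')=\eta(\gamma,\gamma')+\Big\langle\!\Big\langle\gamma,\frac{\gamma'}{z-\bar\psi}\Big\rangle\!\Big\rangle_{0,2}.
\]
It satisfies $z\partial_\gamma S=\gamma\star S$ and $S(z)^{-1}=S(-z)^*$. Since $c_1(\cX)=0$, at $t=0$ we also have
\begin{equation}\label{eq:homog}
S_\nu(z)=\nu^{-\age}\,S(z/\nu)\,\nu^{\age}.
\end{equation}
For $2g-2+n>0$, the ancestor--descendant formula \cite{KM,Giv} reads
\begin{equation}\label{eq:KM}
\Big\langle\!\Big\langle\frac{\gamma_1}{z_1-\bar\psi_1},\dots,\frac{\gamma_n}{z_n-\bar\psi_n}\Big\rangle\!\Big\rangle_{g,n}
=\int_{\Mbar_{g,n}}\frac{\Omega_{g,n}\big(S(z_1)\gamma_1,\dots,S(z_n)\gamma_n\big)}{\prod_m(z_m-\psi_m)} .
\end{equation}
By localization, each coefficient in $(q,t)$ of these series is rational in the variables $z$. We always expand it at $z=0$.

\subsection{The Givental--Teleman $R$-matrix}

At the origin the Frobenius algebra is $\bigoplus_pZ(\bC[G_p])$, so $\Omega$ is semisimple. Let $e_1,\dots,e_N$ be orthonormal multiples of the primitive idempotents, and let $e_i^0$ be their values at the origin. Each index $i$ lies over one fixed point $p$. Write $\one=\sum v_ie_i$; all $v_i$ are nonzero. We identify operators on $H$ with matrices in the basis $e_i$.

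\begin{theorem}[Givental--Teleman \cite{Giv,Tel}]\label{thm:GT}
A semisimple CohFT with flat unit has a unique $R$-matrix $R(z)=1+R_1z+\cdots$, and $R(z)^{-1}=R(-z)^\sT$. Its ancestor integrals are sums over stable graphs with vertices colored by the indices $i$, divided by automorphisms. A vertex of genus $g'$ and valence $n'$ contributes $v_i^{2-2g'-n'}$ times the integral over $\Mbar_{g',n'}$ of the following factors:
\begin{align*}
\text{edge:}&\quad \frac{\delta_{ij}-\big(R(-\psi)^\sT R(-\psi')\big)_{ij}}{\psi+\psi'},\\
\text{dilaton leaf:}&\quad \psi\big(v-R(-\psi)^\sT v\big)_i,\\
\text{ordinary leaf with input }\gamma(\psi)\text{:}&\quad \big(R(-\psi)^\sT\gamma(\psi)\big)_i .
\end{align*}
\end{theorem}

Let
\[
\Theta(r;a)=\exp\sum_{m\geq1}\frac{(-1)^mB_{m+1}(a)}{m(m+1)}\,r^{-m},
\qquad
\Delta(z)\one_h=\prod_j\Theta(w_j/z;a_j)\,\one_h ,
\]
where the $B_m$ are the Bernoulli polynomials. By Stirling's formula, $\Theta(r;a)$ is the asymptotic series of $\sqrt{2\pi}\,r^{r+a-1/2}e^{-r}/\Gamma(r+a)$. Put $(r)_m=\Gamma(r+m)/\Gamma(r)$, a rational function of $r$ for every $m\in\bZ$. For integers $w\neq0$ and $k$ we obtain the identity of formal series
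\begin{equation}\label{eq:stirling}
\frac{\Theta(w(s+k);a)}{\Theta(ws;a)}=\frac{(ws)^{wk}}{(ws+a)_{wk}}\,e^{-wk}\Big(1+\frac ks\Big)^{w(s+k)+a-1/2}.
\end{equation}

\begin{lemma}[Givental's factorization]\label{lem:factor}
There are canonical coordinates $u_i$, vanishing at the origin, such that
\begin{equation}\label{eq:factor}
e^{u_i/z}R(z)e_i=S(z)\Delta(z)e_i^0 .
\end{equation}
\end{lemma}

\begin{proof}
At the origin, $\Omega$ is the sum of the theories of $BG_p$ twisted by the inverse Euler class of $V_p$. Its $R$-matrix is $\Delta$, by quantum Riemann--Roch \cite{Tse,LZ}. Thus \eqref{eq:factor} holds there.

The $R$-matrix of a shifted CohFT satisfies Dubrovin's equation \cite{Giv,Tel}, so both sides solve $z\partial_\gamma Y=\gamma\star Y$. Let $D$ be an equivariant ample class, and define the derivation $\partial^D$ by $\partial^Dq^\beta=(D\cdot\beta)q^\beta$. Normalize $u_i$ by $\partial^Du_i=\partial_Du_i-D|_p$. By the divisor equation, both sides also solve $z\partial^DY=D\star Y-D|_p\,Y$. These equations have at most one solution with a given value at the origin, because $z(D\cdot\beta)+D|_p-D\cup$ is invertible over $\bC((z))$ when $D\cdot\beta\neq0$.
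\end{proof}

\section{Rationality of the shift operator}\label{sec:shift}

In this section we prove the geometric input of the paper. The construction of the B-model uses only the following property.

\begin{definition}[Rational shift operator]
A semisimple CohFT with flat unit, over an algebraically closed field $K$ of characteristic zero, has a \emph{rational shift operator} if there is an invertible diagonal matrix $\Lambda$ for which the series $A(s)$ in \eqref{eq:A} is the expansion at $s=\infty$ of a matrix over $K(s)$.
\end{definition}

Let $\mathcal E=[(\cX\times(\bC^2\setminus0))/\bT]\to\bP^1$ be the Seidel space. The torus $\widehat\bT=\bT\times\bC^\times$ acts on it: the first factor acts on the fibers and the second rotates the base. We choose the conventions and specialize the parameters so that the tangent weights of $\bP^1$ at $0,\infty$ are $1,-1$, and $\nu$ takes the values $s+1$ and $s$ on the fibers over $0$ and $\infty$.

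Each fixed point $p$ gives a section $\bP^1\times BG_p$ of class $\kappa_p$. Fix one such point $p_0$. The differences $\kappa_p-\kappa_{p_0}$ are fiber classes.

\begin{theorem}[Rationality]\label{thm:rational}
Let $\cX$ be admissible. For $i$ over $p$, set
\[
\Lambda_i=e^{u_i}\,q^{\kappa_p-\kappa_{p_0}}\prod_jw_j^{-w_j}.
\]
There is a nonzero $\mathsf p\in\mathbb Q[s]$ with rational roots such that $\mathsf p(s)A(s)$ is a polynomial matrix. Moreover,
\begin{equation}\label{eq:Agenus0}
A(s)=S\Big(\frac1{s+1}\Big)\Big(1+\frac1s\Big)^{\age-(d+1)/2}\,\mathsf D(s)\,S\Big(\frac1s\Big)^{-1},
\end{equation}
where $\mathsf D(s)\one_h=q^{\kappa_p-\kappa_{p_0}}\prod_j(w_js+a_j)_{w_j}^{-1}\,\one_h$.
\end{theorem}

\begin{proof}
\emph{Step 1: the formula for $A$.}
Substitute \eqref{eq:factor} into \eqref{eq:A}. The exponentials combine with $\Lambda_i$ to give $e^{-u_i}\Lambda_i$, which depends only on $p$ and so commutes with $\Delta$. Multiply \eqref{eq:stirling} with $k=1$ over all $j$. Since $\sum w_j=0$, the eigenvalue of $\Delta(\frac1{s+1})\Delta(\frac1s)^{-1}$ on $\one_h$ is
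\[
\Big(1+\frac1s\Big)^{\age(h)-d/2}\prod_j\frac{w_j^{w_j}}{(w_js+a_j)_{w_j}} .
\]
This proves \eqref{eq:Agenus0}. In Steps 2 and 3 we set $t=0$.

\emph{Step 2: localization on the Seidel space.}
Let $\iota_0,\iota_\infty$ be the inclusions of the two fixed fibers, and put
\[
G(\gamma,\gamma')=\sum_\kappa q^{\kappa-\kappa_{p_0}}\langle\iota_{0*}\gamma,\iota_{\infty*}\gamma'\rangle^{\mathcal E}_{0,2,\kappa},
\]
where $\kappa$ runs over classes of degree one over $\bP^1$.

A $\widehat\bT$-fixed stable map has one horizontal component, which maps to some $\bP^1\times BG_p$. The other components lie in the two fixed fibers. Only maps with the first marking over $0$ and the second over $\infty$ contribute. The weights $\pm1$ of the base directions cancel between the insertions, the nodes and the deformations of the components.

We now apply the gluing formula for virtual classes, as in \cite[Thm.~3.14]{Iri} and, for orbifold graph spaces, \cite{CCK}. The part over $0$ has the node-smoothing factor $1/(1-\bar\psi)$. Together with the term in which the marking lies on the horizontal component, it inserts the class $S_{s+1}(1)^*\gamma$ at the point $0$ of that component. In the same way, the part over $\infty$ inserts $S_s(-1)^*\gamma'=S_s(1)^{-1}\gamma'$.

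The horizontal component is a $G_p$-torsor with monodromy $h$ at $\infty$ and $h^{-1}$ at $0$. Its vertical tangent bundle is a sum of line bundles $L_j$ of degree $w_j$. The local sections of $L_j$ at $\infty$ have weights $w_js+a_j+k$ with $k\geq0$. Therefore
\[
e\big(R\Gamma(L_j)\big)=
\begin{cases}
(w_js+a_j)_{w_j},&a_j\neq0,\\
(w_js)_{w_j}\cdot w_j(s+1),&a_j=0,
\end{cases}
\]
for either sign of $w_j$. The extra factors $w_j(s+1)$ form the Euler class of $V_p^h$ at $\nu=s+1$, and they convert the pairing of $BG_p$ into $\eta_{s+1}$. Hence
\begin{equation}\label{eq:G}
G(\gamma,\gamma')=\eta_{s+1}\big(\gamma,\;S_{s+1}(1)\,\mathsf D(s)\,S_s(1)^{-1}\gamma'\big).
\end{equation}

\emph{Step 3: a uniform denominator.}
Embed $X_{\rm aff}$ equivariantly as a closed subvariety of a representation of $\bT$. Let $\mathcal V$ be the associated vector bundle on $\bP^1$, so that the coarse space of $\mathcal E$ is projective over the total space of $\mathcal V$. Write $H^0(\bP^1,\mathcal V)=P^0\oplus P'$, where $P^0$ is the $\widehat\bT$-invariant part and $P'$ is the moving part.

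A stable map of genus zero and degree one over $\bP^1$ determines a section of $\mathcal V$. This gives an equivariant morphism from each moduli space $\Mbar_{0,2}(\mathcal E,\kappa)$ to $P^0\oplus P'$. It is proper, because $\mathcal E$ is proper over $\mathcal V$ with projective coarse space.

Its $P'$-component is a section of the trivial bundle with fiber $P'$. The zero locus of this section maps to invariant sections with values in $X_{\rm aff}$. These are constant, with values in the finite set $X_{\rm aff}^\bT$. So the zero locus is proper, and $e(P')$ times the virtual class is supported on it.

It follows that, for non-localized classes $\gamma,\gamma'$, every coefficient of $e(P')G(\gamma,\gamma')$ is a polynomial in $s$. The factor $e(P')$ is a product of linear forms over $\bZ$ and does not depend on $\kappa$.

Take for $\gamma,\gamma'$ the classes $e(V_p^h)\one_h$, which are pushed forward from the fixed points. Compare \eqref{eq:G} with \eqref{eq:Agenus0} by means of \eqref{eq:homog}. In the basis $\one_h$, the entries of $A$ are those of $G$ multiplied by constants and powers of $s$ and $s+1$. The exponents are integers because the ages are integers and $d$ is odd. Thus one polynomial $\mathsf p$, as in the statement, clears the denominators of all Novikov coefficients of $A$ at $t=0$.

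\emph{Step 4: dependence on $t$.}
In the flat basis, \eqref{eq:Agenus0} gives
\[
\partial_\gamma A=(s+1)(\gamma\star)A-sA\,(\gamma\star).
\]
By induction on the degree in $t$, every coefficient in $(q,t)$ of $\mathsf pA$ is a polynomial in $s$. By \eqref{eq:A}, $A$ is a power series in $1/s$, so these polynomials have degree at most $\deg\mathsf p$. Hence $\mathsf pA$ is a polynomial over $K$.
\end{proof}

\section{The B-model: Fuchsian system, kernel, and recursion}\label{sec:B}

In this section and the next, $\Omega$ is any semisimple CohFT with a rational shift operator. We construct its spectral curve from $A$ and define the recursion.

\subsection{The shift operator as a resolvent}

Choose square roots of the $\Lambda_i$, and set
\[
\sG(\sigma)=\frac1{\sigma-\frac12}\,\Lambda^{-1/2}A\big(\sigma-\tfrac12\big)\Lambda^{-1/2}.
\]

\begin{proposition}[Orthogonal realization]\label{prop:dilation}
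There are a finite-dimensional space $\hH$ with a nondegenerate symmetric form, an isometric inclusion $H\subset\hH$, and a skew operator $\theta$ on $\hH$ such that
\begin{equation}\label{eq:resolvent}
\sG(\sigma)=\pi(\sigma+\theta)^{-1}\big|_H ,
\end{equation}
where $\pi$ is the orthogonal projection onto $H$. The subspaces $\theta^kH$ span $\hH$, and $(e_i,\theta e_j)=0$ whenever $\Lambda_i=\Lambda_j$.
\end{proposition}

\begin{proof}
Since $R(z)^{-1}=R(-z)^\sT$, we have
\begin{equation}\label{eq:Gsym}
\sG(\sigma)=\big(\sigma^2-\tfrac14\big)^{-1/2}\Lambda^{-1/2}R\Big(\frac1{\frac12+\sigma}\Big)\Lambda\,R\Big(\frac1{\frac12-\sigma}\Big)^\sT\Lambda^{-1/2},
\end{equation}
where the scalar factor is an odd series $\sigma^{-1}+\cdots$. Thus $\sG(-\sigma)^\sT=-\sG(\sigma)$. Write $\sG=\sum_{k\geq0}(-1)^k\sG_k\sigma^{-k-1}$. Then
\[
\sG_0=1,\qquad \sG_k^\sT=(-1)^k\sG_k,\qquad \sG_1=\Lambda^{-1/2}[\Lambda,R_1]\Lambda^{-1/2}.
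\]

On the polynomial module $H[\tau]$, define
\[
(\tau^k\gamma,\tau^l\gamma')=(-1)^k\gamma^\sT\sG_{k+l}\gamma' .
\]
This form is symmetric, and multiplication by $\tau$ is skew. Let $\hH$ be the quotient by the radical, and let $\theta$ be induced by $\tau$. Since $\sG_0=1$, the space $H$ embeds isometrically. Also $\pi\theta^k|_H=\sG_k$, which is \eqref{eq:resolvent}.

Choose a nonzero polynomial $f=\sum f_l\sigma^l$ such that $f\sG$ is polynomial. Then $\sum_l(-1)^lf_l\sG_{k+l}=0$ for all $k\geq0$, so $f(-\theta)=0$. Hence $\hH$ has finite dimension. The last assertion follows from the formula for $\sG_1$.
\end{proof}

For an admissible target, Theorem~\ref{thm:rational} shows in addition that $\theta$ has rational eigenvalues.

\subsection{The vanishing solutions}

Put $U=\Lambda\pi$ and consider the system \eqref{eq:system}. Since $\theta$ is skew and $U$ is self-adjoint, the pairing
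\[
\langle I|J\rangle=\big(I,(\lambda-U)J\big)
\]
of two solutions is constant. Near $\Lambda_i$ we use the coordinate $\zeta$ given by
\[
\lambda=\Lambda_ie^{\zeta^2/2},\qquad \partial_x=\lambda\partial_\lambda=\zeta^{-1}\partial_\zeta .
\]

\begin{lemma}[Vanishing solutions]\label{lem:vanishing}
For each $i$ there is a unique formal solution, odd in $\zeta$, of the form
\[
I_i=\Lambda_i^{-1/2}e_i\,\zeta^{-1}+O(\zeta).
\]
The solutions $I_j$ with $\Lambda_j=\Lambda_i$ satisfy $\langle I_j|I_k\rangle=\frac12\delta_{jk}$. Their orthogonal complement consists of the solutions regular at $\Lambda_i$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the span of the $e_j$ with $\Lambda_j=\Lambda_i$. The residue of the system at $\Lambda_i$ is $\Pi(\theta-\frac12)$. Since $\Pi\theta\Pi=0$, it is diagonalizable, with eigenvalue $-\frac12$ on the image of $\Pi$ and eigenvalue $0$ on a complement. There is no resonance, so the Frobenius method gives the $I_j$ uniquely, together with a complementary space of regular solutions.

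The value of $\langle I_j|I_k\rangle$ is read from the constant term in $\zeta$. The pairing of $I_j$ with a regular solution is both constant and odd in $\zeta$, so it vanishes.
\end{proof}

\subsection{The kernel}

A rational tensor in $\hH^{\otimes n}\otimes K(\lambda_1,\dots,\lambda_n)$ can be paired with one solution of \eqref{eq:system} in each variable. We call the resulting multilinear expression an \emph{equivariant function}, and its product with $d\lambda_1\cdots d\lambda_n$ an \emph{equivariant form}. By \eqref{eq:system}, equivariant functions are closed under differentiation.

The $\xi_j$ in \eqref{eq:xy} are equivariant functions, and $dy$ and $B$ are equivariant forms. A superscript $i$ means that an argument is evaluated on $I_i$ and expanded in $\zeta$.

\begin{lemma}[Translation identity]\label{lem:translation}
The form $B$ is symmetric. The function $b=B/dx_1dx_2$ satisfies
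\begin{equation}\label{eq:translation}
(\partial_{x_1}+\partial_{x_2})\,b=-\sum_j\partial_x\xi_j\otimes\partial_x\xi_j .
\end{equation}
\end{lemma}

\begin{proof}
Symmetry follows from \eqref{eq:B}, because $\theta$ is skew. For solutions $I=I(\lambda_1)$ and $J=J(\lambda_2)$, set
\begin{equation}\label{eq:phi}
\phi_1=\lambda_1\frac{(I,(\lambda_2-U)J)}{\lambda_1-\lambda_2},\qquad
\phi_2=\lambda_2\frac{((\lambda_1-U)I,J)}{\lambda_2-\lambda_1}.
\end{equation}
The derivative of $(\lambda-U)J$ is $(\theta+\frac12)J$. This gives $b=\partial_{x_2}\phi_1$, and by symmetry $b=\partial_{x_1}\phi_2$. Moreover,
\[
\phi_1+\phi_2=-(I,UJ)=-\sum_j\xi_j(I)\,\xi_j(J).
\]
Applying $\partial_{x_1}\partial_{x_2}$ proves \eqref{eq:translation}.
\end{proof}

Only the components along $H$ occur in \eqref{eq:translation}. This is the reason for extending $U$ by zero on $H^\perp$.

\subsection{The recursion}

Let $y^i=v_i\zeta+O(\zeta^3)$ be the odd primitive of $(dy)^i$.

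\begin{definition}[The recursion]\label{def:recursion}
Put $\omega_{0,2}=B$ and $L=\{\lambda_1,\dots,\lambda_n\}$. For $2g-1+n>0$, define
\begin{multline}\label{eq:recursion}
\omega_{g,n+1}(\lambda_0,L)=-\sum_{i=1}^N\Res_{\zeta=0}\frac{\int_0^\zeta B^{i}(\lambda_0,\cdot)}{2\,y^i(\zeta)\,dx}
\bigg(\omega^{ii}_{g-1,n+2}(\zeta,\zeta,L)\\
+\sum_{\substack{g_1+g_2=g\\ L_1\sqcup L_2=L}}\omega^i_{g_1,|L_1|+1}(\zeta,L_1)\,\omega^i_{g_2,|L_2|+1}(\zeta,L_2)\bigg).
\end{multline}
The superscripts refer to the arguments at $\zeta$, and terms of type $(0,1)$ are omitted. The symbol $\omega_{0,2}^{ii}(\zeta,\zeta)$ denotes the restriction to the diagonal of $B^{ii}-\frac12dx_1dx_2/(x_1-x_2)^2$. For $g\geq2$, set
\[
F_g^B=\frac1{2-2g}\sum_i\Res_{\zeta=0}\Big(\int_0^\zeta y^i\,dx\Big)\,\omega^i_{g,1}.
\]
\end{definition}

This is the usual recursion, written in terms of the parts of the forms that are odd under $\zeta\mapsto-\zeta$. Its input is the finite set of data $(\theta,U,v)$.

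\section{The $R$-matrix comparison}\label{sec:R}

In this section we express the local expansions of $\xi_j$, $y$ and $B$ in terms of $R$.

\subsection{The formal Mellin transform}

Define a bijection $\cM$ from odd Laurent series in $\zeta$ to Laurent series in $1/s$ by
\[
\cM[\zeta^{2k-1}]=(2k-1)!!\,(-s)^{-k},\qquad k\in\bZ,
\]
where $(2k+1)!!=(2k+1)(2k-1)!!$ for all $k$. It is the normalized stationary-phase expansion of $\int\lambda^sf\,dx$. A check on monomials, using the binomial series, gives
\begin{equation}\label{eq:rules}
\cM[\partial_xf]=-s\,\cM[f],\qquad
\cM[e^{c\zeta^2/2}f](s)=\Big(1+\frac cs\Big)^{-1/2}\cM[f](s+c).
\end{equation}

\begin{theorem}[$R$-matrix comparison]\label{thm:R}
For all $i$ and $j$, we have $\cM[\xi_j^i]=R(1/s)_{ji}$.
\end{theorem}

\begin{proof}
Write $\sqrt{s(s-1)}$ for the series $s(1-1/s)^{1/2}$. Define
\[
\hat I(s)=\sqrt{s(s-1)}\;\Lambda_i^{-1}\big(s-\tfrac12+\theta\big)^{-1}\Lambda^{1/2}R\Big(\frac1{s-1}\Big)e_i\in\hH[[1/s]].
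\]
Its constant term is $\Lambda_i^{-1/2}e_i$. By \eqref{eq:resolvent} and \eqref{eq:Gsym} at $\sigma=s-\frac12$,
\begin{equation}\label{eq:piI}
\pi\hat I(s)=\Lambda^{-1/2}R(1/s)e_i .
\end{equation}
Hence $U\hat I(s-1)=\Lambda^{1/2}R(\frac1{s-1})e_i$, and the definition of $\hat I$ becomes
\[
\big(s-\tfrac12+\theta\big)\hat I(s)=\sqrt{s(s-1)}\;\Lambda_i^{-1}U\hat I(s-1).
\]
By \eqref{eq:rules}, this is the transform of $\partial_xI-U\lambda^{-1}\partial_xI=(\theta-\frac12)I$, which is \eqref{eq:system}. The uniqueness in Lemma~\ref{lem:vanishing} gives $\hat I=\cM[I_i]$. The theorem now follows from \eqref{eq:piI}.
\end{proof}

\subsection{The local weights}

Write
\[
y^i=\sum_{k\geq1}y_{ik}\frac{\zeta^{2k-1}}{(2k-1)!!},\qquad
B^i(\lambda_0,\zeta)=-\sum_{k\geq0}\vartheta_{ik}(\lambda_0)\frac{\zeta^{2k}\,d\zeta}{(2k-1)!!}.
\]
The second expansion contains only even nonnegative powers, because this is true of $I_i\,d\lambda/d\zeta$. Each $\vartheta_{ik}$ is an equivariant one-form.

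\begin{proposition}[Edges and leaves]\label{prop:weights}
The kernel has an expansion
\begin{equation}\label{eq:Bexp}
B^{ij}=\bigg(\delta_{ij}\frac{\zeta_1^2+\zeta_2^2}{(\zeta_1^2-\zeta_2^2)^2}
+\sum_{k,l\geq0}B^{ij}_{kl}\frac{\zeta_1^{2k}\zeta_2^{2l}}{(2k-1)!!\,(2l-1)!!}\bigg)d\zeta_1d\zeta_2,
\end{equation}
and
\begin{align}
\sum_{k,l}B^{ij}_{kl}z^kw^l&=\frac{\delta_{ij}-\big(R(-z)^\sT R(-w)\big)_{ij}}{z+w},\label{eq:edge}\\
\sum_ky_{ik}z^k&=z\big(R(-z)^\sT v\big)_i,\label{eq:dilaton}\\
\sum_k\vartheta_{ik}z^k&=\sum_jR(-z)_{ji}\sum_{k\geq0}z^k\,d\big((-\partial_x)^k\xi_j\big).\label{eq:leaf}
\end{align}
\end{proposition}

\begin{proof}
Evaluate $\phi_1$ of \eqref{eq:phi} on $(I_i,I_j)$. Since $(\lambda_2-U)I_j=O(\zeta_2)$, we can write
\[
\big(I_i,(\lambda_2-U)I_j\big)=\frac{\zeta_2}{\zeta_1}\,m(\zeta_1^2,\zeta_2^2)
\]
with $m$ a power series. If $\Lambda_i\neq\Lambda_j$, then $\lambda_1-\lambda_2$ is a unit. If $\Lambda_i=\Lambda_j$, then $(\lambda_1-\lambda_2)/\lambda_1$ is $\frac12(\zeta_1^2-\zeta_2^2)$ times a unit equal to $1$ on the diagonal. In that case $m=\frac12\delta_{ij}$ on the diagonal, by Lemma~\ref{lem:vanishing}. In both cases,
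\[
\phi_1=\frac{\zeta_2}{\zeta_1}\Big(\frac{\delta_{ij}}{\zeta_1^2-\zeta_2^2}+\text{a power series in }\zeta_1^2,\zeta_2^2\Big).
\]
Since $B=d_2\phi_1\,dx_1$, this proves \eqref{eq:Bexp}.

Write $b^{ij}=\delta_{ij}b_0+b_{\rm reg}$ according to \eqref{eq:Bexp}. Direct differentiation gives
\[
(\partial_{x_1}+\partial_{x_2})b_0=-\partial_{x_1}\zeta_1^{-1}\cdot\partial_{x_2}\zeta_2^{-1}.
\]
Subtract $\delta_{ij}$ times this from \eqref{eq:translation}, and apply $\cM$ in both variables, at $s=-1/z$ and $s=-1/w$. Theorem~\ref{thm:R} gives
\[
\Big(\frac1z+\frac1w\Big)\sum_{k,l}B^{ij}_{kl}z^kw^l=\frac{\delta_{ij}-\big(R(-z)^\sT R(-w)\big)_{ij}}{zw},
\]
which is \eqref{eq:edge}. The transform of $\partial_xy^i=\sum_jv_j\xi_j^i$ is \eqref{eq:dilaton}.

Finally, evaluate \eqref{eq:translation} on $I_i$ in the second variable only, and apply $\cM$ in that variable at $s=-1/z$. With $\partial_x$ acting on forms by the Lie derivative, the result is
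\[
(1+z\partial_x)\sum_k\vartheta_{ik}z^k=\sum_jR(-z)_{ji}\,d\xi_j .
\]
Inverting $1+z\partial_x$ gives \eqref{eq:leaf}.
\end{proof}

\section{Descendant remodeling and free energies}\label{sec:main}

We now compare the graph sums and deduce the main theorem.

\subsection{The B-model graph sum}

We use the following form of the local theorem. It consists of algebraic identities, so it holds over any field of characteristic zero.

\begin{theorem}[Eynard, DOSS {\cite{Eyn}, \cite[Thm.~3.7]{DOSS}}]\label{thm:DOSS}
Consider formal disks indexed by $i$, with $dx=\zeta\,d\zeta$ and with odd series $y^i$ as above, where $y_{i1}\neq0$. Let $B^{\rm loc}$ be $\delta_{ij}\,d\zeta_1d\zeta_2/(\zeta_1-\zeta_2)^2$ plus the regular part of \eqref{eq:Bexp}. Run the topological recursion with kernel
\[
\frac{\frac12\int_{-\zeta}^\zeta B^{\rm loc}(\zeta_0,\cdot)}{(y^i(\zeta)-y^i(-\zeta))\,dx}.
\]
Its stable correlators are the graph sums with vertex factor $y_{i1}^{2-2g'-n'}$, edge $\sum B^{ij}_{kl}\psi^k\psi'^l$, dilaton leaf $-\sum_{k\geq2}y_{ik}\psi^k$, and ordinary leaf $\sum_k\vartheta^{\rm loc}_{ik}\psi^k$. On the $j$-th disk,
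\begin{equation}\label{eq:thetaloc}
\vartheta_{ik}^{\rm loc}=-\delta_{ij}(2k+1)!!\,\frac{d\zeta}{\zeta^{2k+2}}-\sum_lB^{ji}_{lk}\frac{\zeta^{2l}\,d\zeta}{(2l-1)!!}.
\end{equation}
\end{theorem}

\begin{lemma}[Global graph sum]\label{lem:global}
The forms $\omega_{g,n}$ of Definition~\ref{def:recursion} are given by the graph sum of Theorem~\ref{thm:DOSS}, with $\vartheta_{ik}^{\rm loc}$ replaced by $\vartheta_{ik}$.
\end{lemma}

\begin{proof}
In \eqref{eq:recursion}, the external variables enter through stable correlators and through the expansion of $B^i$ in the forms $\vartheta_{ik}$. By induction, $\omega_{g,n}$ is a finite linear combination of tensor products of the $\vartheta_{ik}$. Its coefficients obey a recursion that involves only $y^i$, the form $\omega^{ii}_{0,2}(\zeta,\zeta)$, and the expansions $\vartheta_{ik}^j$. By \eqref{eq:Bexp}, these expansions are \eqref{eq:thetaloc}, and
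\[
\omega_{0,2}^{ii}(\zeta,\zeta)=-B^{\rm loc}(\zeta,-\zeta).
\]

Now consider the local recursion. Its kernel is the fraction in \eqref{eq:recursion}, with $\vartheta^{\rm loc}$ in place of $\vartheta$. Its stable correlators are odd under $\zeta\mapsto-\zeta$, which produces the minus sign in \eqref{eq:recursion}.

It remains to discard the even part of $B^{\rm loc}(\zeta,\zeta_m)$. Its products with odd forms cancel in pairs in the sum over splittings. A product of two even parts is $O(\zeta^2)\,d\zeta^2$ and has no residue against the kernel. So the two recursions for the coefficients coincide.
\end{proof}

\subsection{The graph comparison}

Let $\cM_i[\omega]=\cM[\omega^i/dx]$ for an equivariant one-form $\omega$.

\begin{theorem}[Remodeling]\label{thm:main}
Let $\cX$ be admissible, and let $\omega_{g,n}$ and $F_g^B$ be defined from its shift operator. Suppose $n>0$ and $2g-2+n>0$.
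\begin{enumerate}
\item The ancestor formula \eqref{eq:main} holds.
\item With the $m$-th transform evaluated at $s=1/z_m$,
\begin{multline*}
\prod_{m=1}^ne^{u_{i_m}/z_m}\cdot\big(\cM_{i_1}\otimes\cdots\otimes\cM_{i_n}\big)[\omega_{g,n}]\\
=(-1)^n\bigg\langle\!\!\bigg\langle\frac{\Delta(z_1)e^0_{i_1}}{z_1-\bar\psi_1},\dots,\frac{\Delta(z_n)e^0_{i_n}}{z_n-\bar\psi_n}\bigg\rangle\!\!\bigg\rangle_{g,n}.
\end{multline*}
\item For $g\geq2$, we have $F_g^B=\llb\ \rrb_{g,0}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:rational}, the results of Sections~\ref{sec:B} and~\ref{sec:R} apply. Compare Lemma~\ref{lem:global} with Theorem~\ref{thm:GT}. The vertices and dilaton leaves agree by \eqref{eq:dilaton}, and the edges agree by \eqref{eq:edge}. By \eqref{eq:leaf}, the ordinary B-model leaf is the A-model leaf with input
\[
\sum_{j,k}\psi^ke_j\otimes d\big((-\partial_x)^k\xi_j\big).
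\]
This proves (1).

By Theorem~\ref{thm:R} and \eqref{eq:rules}, applying $\cM_i$ at $s=1/z$ to this input gives
\[
-\sum_{k\geq0}\psi^kz^{-k-1}R(z)e_i=-\frac{R(z)e_i}{z-\psi}.
\]
Statement (2) follows from \eqref{eq:factor} and \eqref{eq:KM}.

For (3), consider the functional
\[
\ell(\omega)=-\sum_i\Res_{\zeta=0}\Big(\int_0^\zeta y^i\,dx\Big)\,\omega^i .
\]
By \eqref{eq:thetaloc}, $\ell(\vartheta_{ik})=y_{ik}$, where $y_{i0}=0$. By \eqref{eq:dilaton}, $\ell$ therefore turns the ordinary B-model leaf into the A-model leaf with input $\psi\one$. The unit axiom and the projection formula give
\[
(2g-2)F_g^B=\ell(\omega_{g,1})=\int_{\Mbar_{g,1}}\psi_1\,\Omega_{g,1}(\one)=(2g-2)\int_{\Mbar_g}\Omega_{g,0}.\qedhere
\]
\end{proof}

Since $\Delta(z)$ is invertible, (2) determines all stable descendant correlators. The case $(g,n)=(1,1)$ gives the differential of the genus-one potential. The proofs of (1) and (3) apply to every semisimple CohFT with a rational shift operator.

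\subsection{Other dimensions and weights}

Let $\mathcal Y$ be as in Definition~\ref{def:target}, except that its dimension is arbitrary and its canonical bundle is trivial only up to a character of $\bT$. The weights at each fixed point then have the same sum $c$. An example is $[V/G]$ with the scaling action, for any finite $G\subset SL(V)$.

Choose $r\in\{2,3\}$ with $\dim\mathcal Y+r$ odd. Let $\cX_a=\mathcal Y\times\bC^r$, where the weights $(b_1,\dots,b_r)$ on $\bC^r$ are $(a,-a-c)$ or $(a,a,-2a-c)$.

\begin{corollary}\label{cor:stabilize}
For all large integers $a$, the target $\cX_a$ is admissible. Each of its descendant invariants of genus $g$, divided by $\prod_kb_k^{g-1}$, is a rational function of $a$. Its limit as $a\to\infty$ is the corresponding invariant of $\mathcal Y$. Thus the recursions for the $\cX_a$ determine the stable descendant theory of $\mathcal Y$.
\end{corollary}

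\begin{proof}
Admissibility holds as soon as all $b_k$ are nonzero. A trivial line of weight $b$ inserts the class $b^{g-1}\sum_{m=0}^g(-1)^mc_m(\mathbb E)b^{-m}$, where $\mathbb E$ is the Hodge bundle. The remaining assertions follow, since every $b_k$ tends to infinity with $a$.
\end{proof}

\section{The complex spectral curve}\label{sec:complex}

In this section we interpret the B-model as an equivariant recursion on a Riemann surface, and show that the hypotheses on the target are needed.

\subsection{The monodromy cover}

Suppose that the series $e_i$, $u_i$ and $R_1,R_2,\dots$ converge at a given value of $(q,t)$. This holds trivially at the origin for $[V/G]$. The denominator $\mathsf p$ of Theorem~\ref{thm:rational} is independent of $(q,t)$, so the specialized CohFT has a rational shift operator over $\bC$.

The system \eqref{eq:system} is Fuchsian, so the solutions $I_i$ converge. Let $\mathbb V$ be the span of all their analytic continuations to a base point in $\bC^\times\setminus\{\Lambda_i\}$. Let $W\subset GL(\mathbb V)$ be the monodromy group. It preserves $\langle\ |\ \rangle$. By Lemma~\ref{lem:vanishing}, the local monodromy at $\Lambda_i$ is the product of the commuting reflections
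\[
I\longmapsto I-4\langle I|I_j\rangle I_j,\qquad \Lambda_j=\Lambda_i .
\]

The \emph{spectral curve} is the Galois cover $C\to\bC^\times$ with group $W$. It is simply ramified over each $\Lambda_i$. The forms $B$ and $\omega_{g,n}$ are single-valued and meromorphic on powers of $C$, take values in tensor powers of $\mathbb V^*$, and are $W$-equivariant in each variable. Formula \eqref{eq:recursion} takes residues at one representative of each orbit of ramification points, as in the reduced recursion of \cite{GKL,FLM}.

\begin{proposition}[The family of curves]
Fix $q$, and suppose the series converge on an open set of parameters $t$ on which the $\Lambda_i$ are distinct and $\dim\hH$ is constant. Then the $\log\Lambda_i$ are local coordinates, and the monodromy representation on $\mathbb V$ is locally constant.
\end{proposition}

\begin{proof}
The $\log\Lambda_i$ are canonical coordinates, by Theorem~\ref{thm:rational}. The constancy of $\dim\hH$ makes $(\hH,\theta,U)$ vary holomorphically.

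For a solution $I$, put $f(I)=\sum_j\xi_j(I)e_j\in H$. The map $f$ is injective. Indeed, if $\pi I=0$, then $\partial_xI=(\theta-\frac12)I$. Hence $\pi\theta^kI=0$ for all $k$, and $I=0$ because the spaces $\theta^kH$ span $\hH$.

By Theorem~\ref{thm:R}, $\cM[f(I_i)]=R(1/s)e_i$. Differentiation along $\gamma$ at fixed $\lambda$ corresponds under $\cM$ to $\partial_\gamma+s\,\partial_\gamma u_i$. Dubrovin's equation therefore gives
\[
\partial_\gamma f=-\gamma\star\partial_xf
\]
for $f=f(I_i)$. The same equation holds for every constant linear combination of analytic continuations of these functions. If such a combination vanishes identically in $\lambda$ at one value of $t$, then all its $t$-derivatives vanish there. So the linear relations among the continuations are independent of $t$, and so is the monodromy representation.
\end{proof}

Thus the Frobenius manifold is locally a space of covers of $\bC^\times$ with fixed monodromy and moving branch points.

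\subsection{Necessity of the hypotheses}

\begin{proposition}
Let $\bT$ act on $\bC^d$ with nonzero weights $w_j$, and let $\xi$ be the odd series with $\cM[\xi]=R(1/s)=\prod_j\Theta(w_js;0)$. Then $\xi$ satisfies a nonzero linear differential equation with coefficients rational in $\lambda=e^{\zeta^2/2}$ if and only if $d$ is odd and $\sum w_j=0$.
\end{proposition}

\begin{proof}
Sufficiency follows from Theorems~\ref{thm:rational} and~\ref{thm:R}. Conversely, write the equation as $\sum_{k\geq0}\lambda^kp_k(\partial_x)\xi=0$ with polynomials $p_k$, and put $c=\sum w_j$. Apply $\cM$ and divide by $R(1/s)$. By \eqref{eq:rules} and \eqref{eq:stirling},
\[
\sum_kr_k(s)\Big(1+\frac ks\Big)^{c(s+k)-(d+1)/2}=0,
\]
where $r_k$ is rational and is nonzero exactly when $p_k$ is. All terms converge for large $|s|$.

The largest $k$ with $r_k\neq0$ must be positive. Continuation around $s=-k$ fixes the other terms and multiplies the $k$-th term by $\exp\big(2\pi\sqrt{-1}\,(c(s+k)-\frac{d+1}2)\big)$. This factor must be identically $1$, so $c=0$ and $d$ is odd.
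\end{proof}

\appendix

\section{Linear quotients at the orbifold point}\label{app}

These examples illustrate the construction and are not used in the proofs. Let $\cX=[V/G]$ and $t=0$. Then $S=1$, all $\Lambda_i$ equal $\prod w_j^{-w_j}$, and $A$ acts on $\one_h$ by the scalar
\[
A_h(s)=\Big(1+\frac1s\Big)^{\age(h)-(d+1)/2}\prod_j\frac1{(w_js+a_j)_{w_j}} .
\]
By Theorem~\ref{thm:R}, the $\one_h$-component of each $f(I_i)$ is a constant multiple of the series $\xi_h$ with $\cM[\xi_h]=\prod_j\Theta(w_js;a_j)$. If $A_h=\mathsf a/\mathsf b$ with polynomials $\mathsf a,\mathsf b$, then \eqref{eq:rules} gives the hypergeometric equation
\[
\mathsf b(-\partial_x)(\lambda\xi_h)=\mathsf a(-\partial_x)\,\xi_h .
\]

\emph{The space $\bC^3$ with weights $(-1,-1,2)$.}
Here $\Lambda=1/4$ and $\sG=1/\sigma$, so $\hH=H$ and $\theta=0$. The solution is a multiple of $(1-4\lambda)^{-1/2}$. The spectral curve is the familiar mirror curve $\lambda=Y(1-Y)$.

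\emph{The orbifolds $[\bC^2/\Gamma]\times\bC$ with weights $(1,1,-2)$.}
Let $e^{\pm2\pi\sqrt{-1}a}$ be the eigenvalues of $h\in\Gamma\subset SU(2)$, with $0\leq a<1$. Then
\[
A_h=\frac{4s(s+\frac12)}{(s+a)(s+1-a)},\qquad \sG_h=\frac{\sigma}{\sigma^2-(a-\frac12)^2}.
\]
With $\lambda=4\cos^2\varphi$, the odd solution is a multiple of $\cos((1-2a)\varphi)/\sin\varphi$. All these functions are algebraic, so $W$ is finite. For the binary dihedral group of order $4m$, put $\mu=e^{\sqrt{-1}\varphi/m}$. Then $\lambda=(\mu^m+\mu^{-m})^2$. Up to a constant, this is the square of the function on the main component of the degenerate Toda curve in \cite{FLM}.

\emph{The space $\bC^5$ with weights $(1,1,1,1,-4)$.}
The invariants are quintuple Hodge integrals, and the equation is
\[
\lambda\,\partial_x^2(\partial_x+1)\,\xi=256\big(\partial_x-\tfrac14\big)\big(\partial_x-\tfrac12\big)\big(\partial_x-\tfrac34\big)\,\xi .
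\]
It is irreducible, and its monodromy at infinity is a unipotent Jordan block of size three \cite{BH}. Thus $W$ is infinite, and $\xi$ is not algebraic. Theorem~\ref{thm:main} computes these integrals on the monodromy cover of this equation.

\begin{thebibliography}{DNOPS}

\bibitem[AGV]{AGV} D. Abramovich, T. Graber and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem[BH]{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem[BKMP]{BKMP} V. Bouchard, A. Klemm, M. Mari\~no and S. Pasquetti, \emph{Remodeling the B-model}, Comm. Math. Phys. 287 (2009).

\bibitem[BMO]{BMO} A. Braverman, D. Maulik and A. Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem[BMS]{BMS} A. Brini, J. Ma and I. Strachan, \emph{Dubrovin duality and mirror symmetry for ADE resolutions}, Proc. R. Soc. A 481 (2025).

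\bibitem[CCK]{CCK} D. Cheong, I. Ciocan-Fontanine and B. Kim, \emph{Orbifold quasimap theory}, Math. Ann. 363 (2015).

\bibitem[Dub]{Dub} B. Dubrovin, \emph{On almost duality for Frobenius manifolds}, Amer. Math. Soc. Transl. Ser. 2, 212 (2004).

\bibitem[DNOPS]{DNOPS} P. Dunin-Barkowski, P. Norbury, N. Orantin, A. Popolitov and S. Shadrin, \emph{Dubrovin's superpotential as a global spectral curve}, J. Inst. Math. Jussieu 18 (2019).

\bibitem[DOSS]{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin and L. Spitz, \emph{Identification of the Givental formula with the spectral curve topological recursion procedure}, Comm. Math. Phys. 328 (2014).

\bibitem[Eyn]{Eyn} B. Eynard, \emph{Invariants of spectral curves and intersection theory of moduli spaces of complex curves}, Commun. Number Theory Phys. 8 (2014).

\bibitem[EO07]{EO07} B. Eynard and N. Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. 1 (2007).

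\bibitem[EO15]{EO15} B. Eynard and N. Orantin, \emph{Computation of open Gromov--Witten invariants for toric Calabi--Yau 3-folds by topological recursion, a proof of the BKMP conjecture}, Comm. Math. Phys. 337 (2015).

\bibitem[FLM]{FLM} B. Fang, Z. Lan and J. Ma, \emph{Involution-equivariant topological recursion and mirror symmetry for the affine binary dihedral Calabi--Yau threefold}, arXiv:2607.07355.

\bibitem[FLYZ]{FLYZ} B. Fang, C.-C. M. Liu, S. Yu and Z. Zong, \emph{Remodeling conjecture with descendants}, arXiv:2504.15696.

\bibitem[FLZ]{FLZ} B. Fang, C.-C. M. Liu and Z. Zong, \emph{On the remodeling conjecture for toric Calabi--Yau 3-orbifolds}, J. Amer. Math. Soc. 33 (2020).

\bibitem[GKL]{GKL} A. Giacchetto, R. Kramer and D. Lewa\'nski, \emph{A new spin on Hurwitz theory and ELSV via theta characteristics}, Selecta Math. 31 (2025).

\bibitem[Giv]{Giv} A. Givental, \emph{Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001); \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

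\bibitem[GP]{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[Iri]{Iri} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

\bibitem[Kal]{Kal} R. E. Kalman, \emph{Mathematical description of linear dynamical systems}, J. SIAM Control 1 (1963).

\bibitem[KM]{KM} M. Kontsevich and Yu. Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem[LZ]{LZ} Z. Lan and Z. Zong, \emph{Twisted equivariant Gromov--Witten theory of the classifying space of a finite group}, arXiv:2309.01473.

\bibitem[LS]{LS} F. Loeser and C. Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991).

\bibitem[Mil14]{Mil14} T. Milanov, \emph{The Eynard--Orantin recursion for the total ancestor potential}, Duke Math. J. 163 (2014).

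\bibitem[Mil15]{Mil15} T. Milanov, \emph{The phase factors in singularity theory}, preprint (2015).

\bibitem[Sei]{Sei} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem[Tel]{Tel} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[Tse]{Tse} H.-H. Tseng, \emph{Orbifold quantum Riemann--Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).

\bibitem[XZ]{XZ} D. Xiong and J. Zhou, \emph{Eynard--Orantin topological recursion, moduli-space Virasoro constraints, and semisimple CohFTs}, arXiv:2610.24980.

\end{thebibliography}

\end{document}
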